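\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\tau}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rosenthal inequalities in distribution]{Noncommutative Rosenthal and Khintchine inequalities in distribution and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Rosenthal inequality at the level of distribution functions for noncommutative random variables that are independent over a subalgebra. No integrability, symmetry or centering is assumed. The singular numbers of the sum dominate, pointwise and with absolute constants, an explicit function of the individual summands. For free variables the two are equivalent. In particular, the noncommutative Khintchine inequality holds in $L_0$. As applications, we obtain Kolmogorov's three series theorem for independence with amalgamation, the Rosenthal inequality for $0<p<1$, and one form of that inequality valid in all symmetric quasi-Banach spaces with finite upper Boyd index and for all moderate modulars.
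\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the distribution of sums of independent operators. In classical probability, the inequalities of Khintchine and Rosenthal are integrated forms of a statement that involves no moments: if a sum of independent variables is bounded with high probability, then, after centering, large summands are rare and the truncated variances have a bounded sum. This is the hard half of Kolmogorov's three series theorem. Quantitative versions of it describe such sums in very general function spaces (\cite{JS,HM}). The noncommutative theory has been built from moment inequalities alone, and our aim is to supply the statement that underlies them.

Let $(x_k)$ be centered and independent over a subalgebra $\N$, with conditional expectation $\E$. Junge and Xu \cite{JX1,JX2} proved that for $2\le p<\infty$,
\begin{equation}\label{i1}
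\Big\|\sum_k x_k\Big\|_p\approx_p\max\Big\{\|s_c(x)\|_p,\ \|s_r(x)\|_p,\ \Big(\sum_k\|x_k\|_p^p\Big)^{1/p}\Big\},
\end{equation}
where $s_c(x)^2=\sum_k\E|x_k|^2$ and $s_r(x)=s_c(x^*)$, and that for $1<p<2$,
\begin{equation}\label{i2}
\Big\|\sum_k x_k\Big\|_p\approx_p\inf_{x=a+b+d}\Big\{\|s_c(a)\|_p+\|s_r(b)\|_p+\Big(\sum_k\|d_k\|_p^p\Big)^{1/p}\Big\}.
\end{equation}
Both are cases of their Burkholder inequalities for martingales; see \cite{JOWZ} for recent work on the constants. Extensions to symmetric spaces were given in \cite{DPPS,JSZ}. Randrianantoanina, Wu and Xu \cite{RWX} used a Davis decomposition with simultaneous control of two norms to extend the martingale forms of \eqref{i1} and \eqref{i2} to the interpolation spaces of $(L_2,L_q)$ and $(L_p,L_2)$ respectively. They asked what happens in spaces such as $L_{2,\infty}$. Cadilhac and Ricard \cite{CR} later described free sums in all fully symmetric spaces and applied this to martingales. Distributional estimates for martingales in terms of Calder\'on type operators appear in \cite{JSWZ}.

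Below $p=1$, the known results mainly concern Khintchine inequalities. These are due to Lust-Piquard and Pisier \cite{LP,LPP} for $p\ge1$. The range $0<p<1$ was settled by Pisier and Ricard \cite{PR}, following \cite{Pis}. Cadilhac \cite{Cad} found a deterministic equivalent for Rademacher sums in interpolation spaces between $L_p$-spaces, and showed that both usual formulas fail in $L_{2,\infty}$. All these results need a moment of positive order. To our knowledge the limiting case $p=0$ has remained open. This is the problem of deciding from its coefficients whether a Rademacher series of operators converges in measure.

We solve this problem for arbitrary independent sequences. We attach to $x=(x_k)$ a decreasing function $\rho_t(x)$. It is the best operator norm bound for the three terms of \eqref{i1}, and for the sum of the centering constants, that can be achieved after removing projections of trace $t$ (Definition~\ref{def}). It depends only on the individual summands. Our main result, Theorem~\ref{main}, states that
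\begin{equation}\label{i3}
\rho_{Ct}(x)\le C\,\mu_t\Big(\sum_kx_k\Big),\qquad t>0,
\end{equation}
with an absolute constant $C$. The reverse inequality holds for free variables, and in general it holds up to an averaging operator. We then deduce one decomposition whose column, row and diagonal parts are dominated by the sum at every $t$ (Theorem~\ref{simul}). For Rademacher signs $(r_k)$, it follows that $\sum_k r_k\otimes c_k$ converges in measure if and only if
\[
c_k=a_k+b_k\quad\text{with}\quad\sum_k|a_k|^2\ \text{ and }\ \sum_k|b_k^*|^2\ \text{ convergent in measure.}
\]
More generally, we obtain the three series theorem for independence over any subalgebra. This covers series of independent random operators and free series with amalgamation. For independence over the scalars, see Batty \cite{Bat} and, in the free case, Bercovici \cite{Ber}. We also extend \eqref{i2} to $0<p<1$, with constants independent of $p$ when the norms are raised to the power $p$.

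The proof rescales the summands on both sides by contractions of $\N$, which can only decrease the singular numbers of the sum. The contractions and the centering are chosen by minimizing a logarithmic determinant. The rescaled variables are so well spread that a fourth moment argument applies. The rescaling is related to operator scaling \cite{Gur}, to the fixed point equation for operator-valued semicircular elements \cite{HRS}, and to the M-estimators of location and scatter of \cite{KT}. The strategy of extrapolating down from a higher moment after a change of density is Pisier's \cite{Pis}. An algebraic analogue of the Rademacher case is Flanders' argument \cite{Fla}, which shows that a linear space of matrices of small rank has a large common zero block.

In Section~2 we fix notation and record the facts on independence that we use. Section~3 contains the distribution inequality, the simultaneous decomposition and their Rademacher versions. Section~4 treats symmetric spaces, modular inequalities and the convergence of series.

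\section{Preliminaries}

\subsection{Singular numbers and symmetric spaces}
Throughout, $\M$ is a von Neumann algebra with a faithful normal finite trace $\T$. The trace is not normalized and no constant depends on $\T(1)$, so matrix algebras with the usual trace are included. We write $L_0(\M)$ for the algebra of measurable operators, $\|\cdot\|$ for the operator norm, and $e^\perp=1-e$. The letter $C$ denotes absolute constants, which may change from line to line. For $x\in L_0(\M)$, put
\begin{gather*}
\nu(x,\lambda)=\T\big(\chi_{(\lambda,\infty)}(|x|)\big),\qquad \rk x=\nu(x,0),\\
\mu_t(x)=\inf\{\lambda\ge0:\nu(x,\lambda)\le t\}.
\end{gather*}
We use the following facts from \cite{FK}, also for rectangular matrices over $\M$. We have $\mu_t(x)\le\lambda$ if and only if $\nu(x,\lambda)\le t$. The function $\nu(x,\cdot)$ is unchanged by taking adjoints and does not increase when $x$ is multiplied by contractions. Moreover,
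\begin{equation}\label{nu}
\begin{split}
\nu(x+y,\lambda+\lambda')&\le\nu(x,\lambda)+\nu(y,\lambda'),\\
\nu(xy,\lambda\lambda')&\le\nu(x,\lambda)+\nu(y,\lambda').
\end{split}
\end{equation}
Since $u^2\le K/2+u^4/(2K)$, we also have the Paley--Zygmund type inequality
\begin{equation}\label{PZ}
\|X\|_2^2\le\lambda^2\rk X+\frac K2\,\nu(X,\lambda)+\frac1{2K}\|X\|_4^4,\qquad K,\lambda>0.
\end{equation}

If $E$ is a symmetric quasi-Banach function space on $(0,\infty)$, we set $\|x\|_E=\|\mu(x)\|_E$. Dilations are bounded on $E$. The space has \emph{finite upper Boyd index} if there is $q_0<\infty$ with $\|g(s\,\cdot)\|_E\le C_Es^{-1/q_0}\|g\|_E$ for all $s\ge1$.

\subsection{Independence}
Let $\N\subset\M$ be a von Neumann subalgebra and $\E$ the trace preserving conditional expectation onto $\N$. An element $u$ is \emph{centered} if $\E u=0$. As in \cite{JX2}, subalgebras $\A_k$ containing $\N$ are \emph{independent over $\N$} if $\E(ab)=\E(a)\E(b)$ whenever $a\in\A_k$ and $b$ lies in the algebra generated by $(\A_j)_{j\ne k}$. This includes freeness with amalgamation over $\N$. It also includes classically independent random elements of $\N$.

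For a finite sequence of centered $u_k\in\A_k$, we have $\E|\sum_ku_k|^2=s_c(u)^2$. By \cite{JX2},
\begin{equation}\label{Ros}
\Big\|\sum_ku_k\Big\|_q\le C_q\max\Big\{\|s_c(u)\|_q,\|s_r(u)\|_q,\Big(\sum_k\|u_k\|_q^q\Big)^{1/q}\Big\},\quad 2\le q<\infty.
\end{equation}
If the $\A_k$ are free over $\N$, Voiculescu's inequality (\cite{Voi}, see \cite{Ju} for the amalgamated case) gives
\begin{equation}\label{Voi}
\Big\|\sum_ku_k\Big\|\le\|s_c(u)\|+\|s_r(u)\|+\max_k\|u_k\|.
\end{equation}
We record two elementary lemmas.

\begin{lemma}\label{four}
For centered $u_k\in\A_k$,
\[
\Big\|\sum_ku_k\Big\|_4^4\le\|s_c(u)\|_4^4+2\|s_r(u)\|_4^4+\sum_k\|u_k\|_4^4 .
\]
\end{lemma}

\begin{proof}
Expand the left side into terms $\T(u_i^*u_ju_k^*u_l)$. A term in which some index occurs exactly once vanishes. For $i\ne j$, we have $\T(|u_i|^2|u_j|^2)=\T(\E|u_i|^2\,\E|u_j|^2)$, and the same holds for adjoints. The crossing terms satisfy $|\T((u_i^*u_j)^2)|\le\|u_i^*u_j\|_2^2=\T(|u_i^*|^2|u_j^*|^2)$.
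\end{proof}

\begin{lemma}\label{double}
Let $\M'$ be a copy of $\M$, and let $\A_k'\subset\M'$ be the copy of $\A_k$. In the tracial free product $\M*_\N\M'$, the algebras $\A_1,\dots,\A_n,\A_1',\dots,\A_n'$ are independent over $\N$.
\end{lemma}

\begin{proof}
Let $a\in\A_k$ be centered, and let $\mathcal B$ be generated by $\N$ and $(\A_j)_{j\ne k}$. By symmetry, it suffices to check $\E(ab)=0$ when $b$ is an alternating product of centered elements of $\mathcal B$ and $\M'$. If $b$ begins with a letter of $\M'$, this is freeness. If it begins with $b_1\in\mathcal B$, then $ab_1$ is centered by independence, and freeness applies again.
\end{proof}

\section{Rosenthal type decompositions in distribution}

In this section $\A_1,\dots,\A_n$ are independent over $\N$, $x_k\in L_0(\A_k)$, and $S=\sum_kx_k$.

\begin{definition}\label{def}
Let $t,\lambda\ge0$. A \emph{$(t,\lambda)$-truncation} of $x=(x_k)$ consists of projections $e,f\in\N$, elements $m_k\in\N$ and centered elements $y_k\in\A_k$ such that
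\begin{gather*}
\max\Big\{\T(e^\perp),\ \T(f^\perp),\ \sum_k\rk(ex_kf-m_k-y_k)\Big\}\le t,\\
\max\Big\{\Big\|\sum_km_k\Big\|,\ \|s_c(y)\|,\ \|s_r(y)\|,\ \max_k\|y_k\|\Big\}\le\lambda .
\end{gather*}
We denote by $\rho_t(x)$ the infimum of all $\lambda$ for which a $(t,\lambda)$-truncation exists.
\end{definition}

The function $\rho(x)$ is nonincreasing. It vanishes for $t\ge\T(1)$, where we may use the \emph{trivial truncation} $e=f=m_k=y_k=0$. It does not depend on the position of the $\A_k$ relative to one another.

\begin{theorem}\label{main}
For every $t>0$, the following hold.
\begin{enumerate}[{\rm(i)}]
\item $\rho_{Ct}(x)\le C\mu_t(S)$, with an absolute constant $C$.
\item $\mu_{4t}(S)\le C_q\sum_{j\ge0}2^{j/q}\rho_{2^jt}(x)$ for every $2\le q<\infty$.
\item If the $\A_k$ are free over $\N$, then $\mu_{3t}(S)\le4\rho_t(x)$.
\end{enumerate}
\end{theorem}

The main assertion is (i). We first treat a situation without diagonal term or centering, which already contains the Khintchine inequality in $L_0$.

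\begin{proposition}\label{model}
Let $v\in\M$, and suppose that every $X=avb$ with $a,b\in\N$ satisfies
\[
\|X\|_4^4\le K\max\big\{\|\E|X|^2\|_2^2,\ \|\E|X^*|^2\|_2^2\big\}.
\]
If $\lambda>0$ and $\nu(v,\lambda)\le t$, then there are projections $e,f\in\N$ with $\T(e^\perp),\T(f^\perp)\le3Kt$ such that $\E|evf|^2\le32\lambda^2$ and $\E|(evf)^*|^2\le32\lambda^2$.
\end{proposition}

\begin{proof}
We may assume $\lambda=1/4$. The maps
\[
A\mapsto(1+\E(v^*Av))^{-1},\qquad B\mapsto(1+\E(vBv^*))^{-1}
\]
reverse order on the positive contractions of $\N$, and their values are at least $(1+\|v\|^2)^{-1}$. Iterating their composition from $A=1$ gives a decreasing sequence. Passing to its strong limit, we obtain invertible positive contractions $A,B\in\N$ with
\[
B^{-1}=1+\E(v^*Av),\qquad A^{-1}=1+\E(vBv^*).
\]
Thus $\xi=A^{1/2}vB^{1/2}$ satisfies $\E|\xi|^2=1-B$ and $\E|\xi^*|^2=1-A$.

Let $g=\chi_{[0,1/2)}(B)$ and $X=\xi g$. Then $\|X\|_2^2\ge\T(g)/2$ and $\nu(X,1/4)\le t$. Both $\E|X|^2$ and $\E|X^*|^2$ are at most $1$, so $\|X\|_4^4\le K\|X\|_2^2$. Now \eqref{PZ} gives $\|X\|_2^2\le\T(g)/8+Kt$, whence $\T(g)\le3Kt$. The same argument applies to $A$.

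Take $e=\chi_{[1/2,1]}(A)$ and $f=g^\perp$. Since $evf=eA^{-1/2}\xi B^{-1/2}f$, we get $\E|evf|^2\le2(B^{-1}-1)f\le2$, and similarly for the adjoint.
\end{proof}

For general summands, the scaling must ignore the size of large values and must also provide the centering. Put
\[
\varphi(u)=\frac u{1+u},\qquad\psi(\xi)=\xi(1+|\xi|^2)^{-1}.
\]

\begin{lemma}\label{scale}
Assume that the $x_k$ are bounded, and let $\eta,\delta>0$. There are invertible positive contractions $A,B\in\N$ and elements $c_k\in\N$ such that $\xi_k=A^{1/2}(x_k-c_k)B^{1/2}$ satisfy $\sum_k\|\E\psi(\xi_k)\|_2^2\le\delta^2$ and
\[
\Big\|\sum_k\E\varphi(|\xi_k^*|^2)-\eta(1-A)\Big\|_2\le\delta,\qquad
\Big\|\sum_k\E\varphi(|\xi_k|^2)-\eta(1-B)\Big\|_2\le\delta .
\]
\end{lemma}

\begin{proof}
By multiplicativity of the Fuglede--Kadison determinant \cite{FuK}, we have $\T\log(b^*ab)=\T\log a+\T\log(b^*b)$ for invertible $a\ge0$ and $b$. Applying $\log u\le u-1$ to $a^{-1/2}a'a^{-1/2}$ therefore gives
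\begin{equation}\label{concave}
\T\log a'\le\T\log a+\T\big(a^{-1}(a'-a)\big)
\end{equation}
for positive invertible $a,a'$. On triples $(A,B,(c_k))$ as in the statement, consider
\[
F=\frac1\eta\sum_k\T\log(1+|\xi_k|^2)+\T(A-1-\log A)+\T(B-1-\log B)\ge0 .
\]
Choose a triple at which $F$ is within $\delta'$ of its infimum.

Let $R=A+\eta^{-1}\sum_k\E\varphi(|\xi_k^*|^2)$. Since $R\ge A$, the operator $A^{1/2}R^{-1}A^{1/2}$ is an invertible positive contraction. Substituting it for $A$ changes $|\xi_k|^2$ into $\xi_k^*R^{-1}\xi_k$. By \eqref{concave}, the resulting change in $F$ is at most
\[
\frac1\eta\sum_k\T\big((R^{-1}-1)\varphi(|\xi_k^*|^2)\big)+\T\big((R^{-1}-1)A\big)+\T\log R=\T(1-R+\log R).
\]
Hence $\T(R-1-\log R)\le\delta'$. As $\|R\|\le1+n/\eta$, it follows that $\|R-1\|_2^2\le2(1+n/\eta)^2\delta'$. The same argument applies to $B$, because $\T\log(1+|\xi|^2)=\T\log(1+|\xi^*|^2)$.

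Finally, by changing $c_k$ we can replace $\xi_k$ with $\xi_k-b_k$ for any $b_k\in\N$. By \eqref{concave}, the change in $\T\log(1+|\xi_k|^2)$ is at most $\|b_k\|_2^2-2\operatorname{Re}\T(b_k^*\psi(\xi_k))$. The choice $b_k=\E\psi(\xi_k)$ gives $\sum_k\|\E\psi(\xi_k)\|_2^2\le\eta\delta'$. It remains to take $\delta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(i)}]
Fix $\eta=1/4000$ and $\eps=(\eta/8)^{1/2}$, so that $\eps<1/40$. By homogeneity, it suffices to assume $\nu(S,\eps/2)\le t$ and to produce a $(Ct,C)$-truncation. We may also assume that the $x_k$ are bounded. Indeed, cutting off their large singular values changes them by operators of total rank at most $t$, and this only affects $C$.

Apply Lemma~\ref{scale}. Below, $o(1)$ denotes a number tending to $0$ with $\delta$, the sequence $x$ being fixed. The letter $h$ denotes a positive element of $\N$ with $\|h\|_1=o(1)$, not always the same one. Set
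\begin{gather*}
p_k=\chi_{(1,\infty)}(|\xi_k|),\qquad q_k=\chi_{(1,\infty)}(|\xi_k^*|),\qquad s=\sum_{k\le n}\T(p_k)=\sum_{k\le n}\T(q_k),\\
w_k=\xi_kp_k,\qquad z_k=\xi_k-w_k,\qquad v_k=z_k-\E z_k .
\end{gather*}
Then $\|z_k\|\le1$. Since $\varphi(u)\le\min(1,u)\le2\varphi(u)$, the lemma gives
\begin{equation}\label{spread}
\begin{split}
\eta(1-B)-h&\le\sum_{k\le n}\E(|z_k|^2+p_k)\le2\eta+h,\\
\eta(1-A)-h&\le\sum_{k\le n}\E(|z_k^*|^2+q_k)\le2\eta+h.
\end{split}
\end{equation}

Next we estimate the means. The polar decomposition of $\xi_k$ shows that
\[
z_k-\psi(\xi_k)=\varphi(|\xi_k^*|^2)^{1/2}\,u_k\,\varphi(|\xi_k|^2)^{1/2}
\]
with $u_k$ a contraction. By the Cauchy--Schwarz inequality for $\E$, there are contractions $u_k'\in\N$ with
\[
\E z_k=\big(\E\varphi(|\xi_k^*|^2)\big)^{1/2}\,u_k'\,\big(\E\varphi(|\xi_k|^2)\big)^{1/2}+\E\psi(\xi_k).
\]
As $\E\varphi(|\xi_k^*|^2)\le\eta+h$, we obtain $|\E z_k|^2\le2\eta\,\E\varphi(|\xi_k|^2)+h$. Summing, and arguing in the same way for adjoints,
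\begin{equation}\label{drift}
\sum_{k\le n}|\E z_k|^2\le2\eta^2+h,\qquad\sum_{k\le n}|\E z_k^*|^2\le2\eta^2+h.
\end{equation}

We now symmetrize. In the algebra of Lemma~\ref{double}, let $\xi_{n+k}=-\xi_k'$, and define $p_k,q_k,w_k,z_k,v_k$ for $n<k\le2n$ by the same formulas as before. Put
\[
Y=\sum_{k\le2n}\xi_k,\qquad W=\sum_{k\le2n}w_k,\qquad Z=Y-W=\sum_{k\le2n}z_k=\sum_{k\le2n}v_k .
\]
The constants $c_k$ cancel, so $Y=A^{1/2}(S-S')B^{1/2}$. Hence
\begin{equation}\label{Y}
\nu(Y,\eps)\le2t .
\end{equation}

\smallskip
\emph{Step 1: the large values do not cancel.} We claim that $s\le2t+o(1)$. Let $P$ be the column $(p_k)_{k\le2n}$, let $Q$ be the row $(q_k)_{k\le2n}$, and let $D=\operatorname{diag}(w_k)$. Then $W=QDP$. Write
\[
PP^*=\bar p+K_1,\qquad Q^*Q=\bar q+K_2,
\]
where $\bar p=\operatorname{diag}(p_k)$ and $\bar q=\operatorname{diag}(q_k)$ have trace $2s$. By independence and \eqref{spread},
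\[
\|K_1\|_2^2=\sum_{j\ne k}\T(p_jp_k)\le\T\Big(\Big(\sum_{k\le2n}\E p_k\Big)^2\Big)\le8\eta s+o(1).
\]
The same bound holds for $K_2$. Therefore $\nu(K_i,1/2)\le32\eta s+o(1)$ for $i=1,2$. The numbers $\nu(P,2)$ and $\nu(Q,2)$ obey this bound too, since for instance $\nu(P,2)=\nu(PP^*,4)\le\nu(K_1,3)$.

Let $G_1=\bar p+K_1\chi_{[0,1/2]}(|K_1|)$ and $G_2=\bar q+K_2\chi_{[0,1/2]}(|K_2|)$. Then $G_1\ge\bar p/2$ and $G_2\ge\bar q/2$. Also $D=\bar qD\bar p$ and $|D|\ge\bar p$. Hence $G_2DG_1$ is bounded below by $1/4$ on the range of $\bar p$. It differs from $Q^*WP^*=(\bar q+K_2)D(\bar p+K_1)$ by an operator of rank at most $64\eta s+o(1)$. Thus
\begin{equation}\label{lower}
\nu(Q^*WP^*,1/5)\ge2s-64\eta s-o(1).
\end{equation}

On the other hand, $Zp_k=(Z-z_k)p_k$, and $Z-z_k=\sum_{j\ne k}v_j-\E z_k$ is independent of $p_k$. Moreover,
\[
\E|Z-z_k|^2=\sum_{j\ne k}\E|v_j|^2+|\E z_k|^2\le\sum_{j\le2n}\E|z_j|^2\le4\eta+h .
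\]
It follows that
\[
\|ZP^*\|_2^2=\sum_k\T\big(p_k\,\E|Z-z_k|^2\big)\le8\eta s+o(1).
\]
Since $Q^*WP^*=Q^*(YP^*-ZP^*)$, we get from \eqref{nu} and \eqref{Y} that
\begin{align*}
\nu(Q^*WP^*,1/5)&\le\nu(Q,2)+\nu(Y,1/40)+\nu(P,2)+\nu(ZP^*,1/20)\\
&\le2t+3264\,\eta s+o(1).
\end{align*}
As $3328\,\eta<1$, comparison with \eqref{lower} proves the claim.

\smallskip
\emph{Step 2: the weights are small only on small projections.} Let $g=\chi_{[0,1/2)}(B)$ and $X=Zg=\sum_{k\le2n}v_kg$. By \eqref{spread} and \eqref{drift},
\begin{equation}\label{X2}
\|X\|_2^2=2\sum_{k\le n}\T\big(g\,(\E|z_k|^2-|\E z_k|^2)\big)\ge\frac\eta2\,\T(g)-2s-o(1).
\end{equation}
The elements $v_kg$ are centered and have norm at most $2$. The squares of their column and row square functions are at most $4\eta+h$, and both have trace $\|X\|_2^2$. Lemma~\ref{four} therefore gives
\[
\|X\|_4^4\le(12\eta+4)\|X\|_2^2+o(1)\le5\|X\|_2^2+o(1).
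\]
Since $\rk W\le2s$, we have $\nu(X,\eps)\le\nu(Z,\eps)\le2t+2s$. Applying \eqref{PZ} with $K=5$ and $\lambda=\eps$, we find
\[
\|X\|_2^2\le\frac\eta4\,\T(g)+10t+10s+o(1).
\]
Together with \eqref{X2} and Step~1, this yields $\eta\,\T(g)/4\le34t+o(1)$. By taking adjoints, the same bound holds for $\chi_{[0,1/2)}(A)$.

\smallskip
\emph{Step 3: construction of the truncation.} Let $e=\chi_{[1/2,1]}(A)$ and $f=\chi_{[1/2,1]}(B)$. The operators $a=eA^{-1/2}$ and $b=B^{-1/2}f$ have norm at most $\sqrt2$. For $k\le n$,
\[
ex_kf=m_k+y_k+aw_kb,\qquad m_k=ec_kf+a(\E z_k)b,\quad y_k=av_kb .
\]
Here $\sum_k\rk(aw_kb)\le s$, the $y_k$ are centered, and $\|y_k\|\le4$. By \eqref{spread}, $s_c(y)^2$ and $s_r(y)^2$ are at most $8\eta+h$. So their spectral projections for $(1,\infty)$ have trace $o(1)$.

We may replace $e$ and $f$ by smaller projections of $\N$ and compress $m_k$ and $y_k$ accordingly. This preserves all the upper bounds on ranks and norms. Thus, for $\delta$ small, we can arrange that
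\[
\T(e^\perp),\ \T(f^\perp)\le Ct,\qquad s\le3t,\qquad\|s_c(y)\|,\ \|s_r(y)\|\le1 .
\]

It remains to bound $m=\sum_km_k$. Put $V=\sum_ky_k$ and $g_0=\chi_{(3,\infty)}(|m|)\in\N$. We have $\rk(eSf-V-m)\le3t$ and $\|Vg_0\|_2^2\le\T(g_0)$. Hence
\[
\T(g_0)=\nu(mg_0,3)\le\nu(S,1)+3t+\nu(Vg_0,2)\le4t+\T(g_0)/4 .
\]
So $\T(g_0)\le6t$. Replacing $f$ by $f\wedge g_0^\perp$ and compressing once more, we obtain a $(Ct,4)$-truncation.
\end{proof}

For the converse estimates, we compare two truncations of the same sequence.

\begin{lemma}\label{compare}
Let $(e,f,m,y)$ and $(e',f',m',y')$ be $(t,\lambda)$-truncations of $x$, and let $u_k=y_k-y_k'$. Then $\sum_k\|u_k\|_2^2\le80\,t\lambda^2$. Moreover,
\[
u_k=a_k+b_k+d_k-\E d_k,
\]
where $a_k,b_k\in\A_k$ are centered, $d_k\in\A_k$, and:
\begin{enumerate}[{\rm(i)}]
\item $s_c(a)$ and $s_r(b)$ have norm at most $2\lambda$ and rank at most $2t$;
\item $\|d_k\|\le4\lambda$ and $\sum_k\rk d_k\le4t$.
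\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar e=e\wedge e'$ and $\bar f=f\wedge f'$. Put $a_k=u_k\bar f^\perp$ and $b_k=\bar e^\perp u_k\bar f$. These satisfy (i).

Compressing both truncations by $\bar e$ and $\bar f$ gives $\bar eu_k\bar f=c_k+d_k'$, with $c_k\in\N$ and $\sum_k\rk d_k'\le2t$. Since $\|u_k\|\le2\lambda$, we have $\nu(c_k,2\lambda)\le\rk d_k'$. So
\[
d_k=\bar eu_k\bar f-c_k\chi_{[0,2\lambda]}(|c_k|)
\]
satisfies (ii). As $\bar eu_k\bar f$ is centered, it equals $d_k-\E d_k$. Finally,
\[
\sum_k\|u_k\|_2^2\le\|s_c(a)\|_2^2+\|s_r(b)\|_2^2+\sum_k\|d_k\|_2^2\le80\,t\lambda^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(ii)} and {\rm(iii)}]
For any $(t,\lambda)$-truncation,
\begin{equation}\label{rank3}
\rk\Big(S-\sum_km_k-\sum_ky_k\Big)\le3t .
\end{equation}
Together with \eqref{Voi}, this gives (iii).

For (ii), let $\delta>0$. For each $j\ge0$ with $2^jt<\T(1)$, choose a $(2^jt,\lambda_j)$-truncation with $\lambda_j=\rho_{2^jt}(x)+\delta$, and call its centered part $y^j$. For the remaining $j$, use the trivial truncation. Two consecutive choices are both $(2^{j+1}t,\lambda_j)$-truncations. For $u=y^j-y^{j+1}$, each of the three terms in \eqref{Ros} is at most $2\lambda_j$ when $q=\infty$. It is at most $C\lambda_j(2^jt)^{1/2}$ when $q=2$, by Lemma~\ref{compare}. By H\"older's inequality and \eqref{Ros},
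\[
\Big\|\sum_k(y_k^j-y_k^{j+1})\Big\|_q\le C_q\lambda_j(2^jt)^{1/q}.
\]
By \eqref{rank3}, $\mu_{4t}(S)\le\lambda_0+t^{-1/q}\|\sum_ky_k^0\|_q$. Summing the finitely many differences and letting $\delta\to0$ proves (ii).
\end{proof}

The truncations at different levels can be assembled into one decomposition. We view a sequence $d=(d_k)$ as an element of $\M\otimes\ell_\infty^n$, with the trace $\sum_k\T(d_k)$.

\begin{theorem}\label{simul}
Assume that the $x_k$ are bounded. Let $\eps>0$ and put $g(t)=\mu_t(S)+\eps\chi_{[0,\T(1))}(t)$. There are $m_k\in\N$, $d_k\in\A_k$ and centered $a_k,b_k\in\A_k$ such that:
\begin{enumerate}[{\rm(i)}]
\item $x_k=m_k+a_k+b_k+d_k$;
\item $\mu_{Ct}(s_c(a))+\mu_{Ct}(s_r(b))+\mu_{Ct}(d)\le Cg(t)$ for every $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $t_0=0$ and $\lambda_j=g(t_j)$. As long as $\lambda_j>0$, let
\[
t_{j+1}=\min\{t\ge2t_j:\ g(t)\le\lambda_j/2\}.
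\]
Since $g$ is right continuous, $t_1>0$. The construction stops at some $J$ with $t_J\ge\T(1)$. By considering separately the cases $t_{j+1}=2t_j$ and $t_{j+1}>2t_j$, we see that
\begin{equation}\label{disc}
g(t)\ge\lambda_j/2\quad\text{for }t<t_{j+1}/2 .
\end{equation}

For $0\le j\le J$, choose a $(Ct_j,C\lambda_j)$-truncation with centered part $y^j$. For $0<j<J$ we use Theorem~\ref{main}(i), and for $j=J$ the trivial truncation. For $j=0$ we take $e=f=1$ and $y_k^0=x_k-\E x_k$. This is a $(0,2\|S\|)$-truncation, because $s_c(y^0)^2=\E|S-\E S|^2$, similarly for $s_r$, and $y_k^0$ is the conditional expectation of $S-\E S$ onto $\A_k$.

Lemma~\ref{compare}, with parameters $(Ct_{j+1},C\lambda_j)$, gives
\[
y^j-y^{j+1}=a^j+b^j+d^j-\E d^j .
\]
Set $a=\sum_ja^j$, $b=\sum_jb^j$, $d=\sum_jd^j$ and $m_k=\E x_k-\E d_k$. Then (i) holds.

Fix $t>0$. The indices with $t_{j+1}\le2t$ satisfy $\sum_j t_{j+1}\le4t$. For the other indices, $\sum_j\lambda_j\le4g(t)$ by \eqref{disc}. Let $f_0\in\N$ be the complement of the supremum of the supports of the $s_c(a^j)$ over the first group. Then $\T(f_0^\perp)\le Ct$, and $a_k^jf_0=0$ for $j$ in that group. The triangle inequality for $\|s_c(\cdot)\|$ gives
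\[
\|s_c(a)f_0\|=\|s_c(af_0)\|\le Cg(t).
\]
This bounds $\mu_{Ct}(s_c(a))$. The same splitting of the indices handles $b$ and $d$.
\end{proof}

We now specialize to a Rademacher sequence $(r_k)$. Here the ambient algebra is $L_\infty(\Omega)\overline\otimes\N$, and $\A_k$ is generated by $r_k$ and $\N$.

\begin{corollary}\label{Kh}
Let $c_1,\dots,c_n\in L_0(\N)$ and $S=\sum_kr_k\otimes c_k$.
\begin{enumerate}[{\rm(i)}]
\item If $t,\lambda>0$ and $\nu(S,\lambda)\le t$, there are projections $e,f\in\N$ with $\T(e^\perp),\T(f^\perp)\le13t$ such that
\[
\sum_k|ec_kf|^2\le32\lambda^2,\qquad\sum_k|(ec_kf)^*|^2\le32\lambda^2 .
\]
\item If the $c_k$ are bounded and $g$ is as in Theorem~\ref{simul}, then $c_k=a_k+b_k$ with $a_k,b_k\in\N$ and, for every $t>0$,
\[
\mu_{Ct}\Big(\Big(\sum_k|a_k|^2\Big)^{1/2}\Big)+\mu_{Ct}\Big(\Big(\sum_k|b_k^*|^2\Big)^{1/2}\Big)\le Cg(t).
\]
\end{enumerate}
\end{corollary}

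\begin{proof}
Choose a projection $f_0\in\N$ with $\T(f_0^\perp)\le t$ such that all $c_kf_0$ are bounded. By Lemma~\ref{four}, Proposition~\ref{model} applies to $Sf_0$ with $K=4$. Replacing the resulting $f$ by $f\wedge f_0$ gives (i).

For (ii), run the proof of Theorem~\ref{simul} with the truncations $m_k=0$ and $y_k=r_k\otimes ec_kf$ provided by (i). In Lemma~\ref{compare} we then have $\bar eu_k\bar f=0$. So no diagonal part appears, and the other two parts have the required form.
\end{proof}

\begin{remark}
Proposition~\ref{model} applies equally to any orthonormal system satisfying the upper noncommutative Khintchine inequality in $L_4$, such as Gaussian variables, lacunary characters and free generators. On the other hand, Theorem~\ref{main}(i) has no analogue for general martingales, even commutative ones. A simple random walk started at $1$ and stopped at $0$ tends to $0$ in measure, although its first step is a Rademacher variable.
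\end{remark}

\section{Applications to noncommutative Burkholder/Rosenthal inequalities}

\subsection{Symmetric spaces}
We keep the notation of Section~3. Our first application extends \eqref{i2} below $p=1$.

\begin{theorem}\label{small}
Let $0<p\le1$ and $x_k\in\A_k$. With constants that do not depend on $p$,
\[
\|S\|_p^p\approx\inf\Big\{\Big\|\sum_km_k\Big\|_p^p+\|s_c(a)\|_p^p+\|s_r(b)\|_p^p+\sum_k\|d_k\|_p^p\Big\}.
\]
The infimum runs over all decompositions $x_k=m_k+a_k+b_k+d_k$ in $\A_k$ with $m_k\in\N$ and $a_k,b_k$ centered.
\end{theorem}

\begin{proof}
By operator concavity of $u\mapsto u^{p/2}$, we have $\|\sum_ka_k\|_p\le\|s_c(a)\|_p$ and $\|\sum_kb_k\|_p\le\|s_r(b)\|_p$. The $p$-triangle inequality then bounds $\|S\|_p^p$ by the infimum.

Conversely, raise the estimate of Theorem~\ref{simul} to the power $p$ and integrate. This bounds the last three terms by $C(\|S\|_p^p+\eps^p\T(1))$. The $p$-triangle inequality gives the same bound for $\|\sum_km_k\|_p^p$. Let $\eps\to0$.
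\end{proof}

In the same way, Corollary~\ref{Kh}(ii) recovers the theorem of Pisier and Ricard \cite{PR} for Rademacher sums, with a constant for the $p$-th powers that stays bounded as $p\to0$. For general spaces, the function $\rho$ replaces both \eqref{i1} and \eqref{i2}.

\begin{theorem}\label{sym}
Let $E$ be a symmetric quasi-Banach function space. If $E$ has finite upper Boyd index, or if the $\A_k$ are free over $\N$, then
\[
\Big\|\sum_kx_k\Big\|_E\approx_E\|\rho(x)\|_E .
\]
\end{theorem}

\begin{proof}
The lower estimate and the free case follow from Theorem~\ref{main}(i) and (iii), since dilations are bounded on $E$. Otherwise, apply Theorem~\ref{main}(ii) with $q>\max(2,q_0)$. The $j$-th term of the series has quasi-norm at most $C_E2^{j/q-j/q_0}\|\rho(x)\|_E$. By the Aoki--Rolewicz theorem, such a geometrically decaying series converges in $E$ with the corresponding bound.
\end{proof}

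This also gives a Burkholder inequality in spaces that lie on neither side of $L_2$, including the spaces $L_{2,q}$ considered in \cite{RWX}. For martingales, closely related results are in \cite{Cad,CR}, and the new feature below is only the explicit formula.

Let $\M_1\subset\dots\subset\M_n=\M$ be a filtration with conditional expectations $\E_k$, and set $\M_0=\M_1$. Let $\A_k=\M*_{\M_{k-1}}\M_k$, and let $\pi_k$ be the embedding of the second factor $\M_k$. We place the $\A_k$ in their free product over $\N=\M$. Then $\E\pi_k(a)=\E_{k-1}(a)$ for $a\in\M_k$. For a martingale $x$ with differences $dx_k$, the sequence $\widehat x=(\pi_k(dx_k))_k$ is thus free over $\M$. It has the same conditioned square functions and the same diagonal distribution as $(dx_k)$.

\begin{corollary}
Let $1<p<q<\infty$, and let $E$ be a symmetric Banach function space which is an interpolation space for $(L_p,L_q)$. Then every martingale $x=(x_k)_{k\le n}$ in $E(\M)$ satisfies $\|x_n\|_E\approx_E\|\rho(\widehat x)\|_E$.
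\end{corollary}

\begin{proof}
The map $J:x_n\mapsto\sum_k\pi_k(dx_k)$ is an isometry on $L_2$. The Burkholder inequalities \cite{JX1} and the Rosenthal inequalities \eqref{i1} and \eqref{i2} involve the same quantities for $(dx_k)_{k\ge2}$ and for its image. Hence $J$ is bounded on $L_s$ for every $1<s<\infty$, and by duality so is $J^*$. Interpolation passes to noncommutative symmetric spaces (see \cite{PX}), and $J^*J$ is the identity. Therefore $\|x_n\|_E\approx_E\|Jx_n\|_E$, and Theorem~\ref{sym} applies.
\end{proof}

\subsection{Modular inequalities}
We return to an arbitrary independent sequence. Since Theorem~\ref{main} is pointwise, its modular form needs no convexity.

\begin{theorem}
Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(0)=0$ and $\Phi(2u)\le C_\Phi\Phi(u)$ for all $u$. Then
\[
\T\Big[\Phi\Big(\Big|\sum_kx_k\Big|\Big)\Big]\approx_\Phi\int_0^\infty\Phi(\rho_t(x))\,dt .
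\]
\end{theorem}

\begin{proof}
The left side equals $\int_0^\infty\Phi(\mu_t(S))\,dt$, so the lower estimate follows from Theorem~\ref{main}(i). Choose $\gamma\ge1$ such that $\Phi(su)\le C_\Phi s^\gamma\Phi(u)$ for $s\ge1$, and take $q>2\gamma$. By Theorem~\ref{main}(ii), $\mu_{4t}(S)\le C_q\max_j2^{2j/q}\rho_{2^jt}(x)$. Hence
\[
\Phi(\mu_{4t}(S))\le C_\Phi'\sum_{j\ge0}2^{2j\gamma/q}\,\Phi(\rho_{2^jt}(x)).
\]
Integration in $t$ produces the convergent series $\sum_j2^{2j\gamma/q-j}$.
\end{proof}

Bounded functions such as $\Phi(u)=\min(1,u^2)$ are allowed. These define the topology of convergence in measure, to which we now turn.

\subsection{The three series theorem}
A series $\sum_ku_k$ converges \emph{bilaterally almost uniformly} if, for every $\eps>0$, there is a projection $g\in\M$ with $\T(g^\perp)<\eps$ such that $\|\sum_{k=l}^{l'}gu_kg\|\to0$ as $l,l'\to\infty$. This implies convergence in measure.

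\begin{theorem}\label{three}
Let $(\A_k)_{k\ge1}$ be independent over $\N$, and let $x_k\in L_0(\A_k)$. The series $\sum_kx_k$ converges in measure if and only if there are $m_k\in\N$ such that:
\begin{enumerate}[{\rm(i)}]
\item $\sum_km_k$ converges in measure;
\item for every $\eps>0$, there are projections $e,f\in\N$ with $\T(e^\perp),\T(f^\perp)<\eps$ and centered $y_k\in\A_k$ such that
\[
\sum_k\rk\big(e(x_k-m_k)f-y_k\big)<\infty,\qquad\sum_k\|y_k\|_2^2<\infty .
\]
\end{enumerate}
In that case $\sum_k(x_k-m_k)$ converges bilaterally almost uniformly.
\end{theorem}

\begin{proof}
Assume (ii). The partial sums of $\sum_ky_k$ form an $L_2$-bounded martingale. By Cuculescu's theorem \cite{Cuc}, they converge in norm after compression by a projection $g_1$ with $\T(g_1^\perp)<\eps$. For $k_0$ large, the operators $e(x_k-m_k)f-y_k$ with $k\ge k_0$ all vanish on a projection $g_2$ with $\T(g_2^\perp)<\eps$. With $g=e\wedge f\wedge g_1\wedge g_2$, we have $g(x_k-m_k)g=gy_kg$ for $k\ge k_0$. Thus (ii) implies the last assertion, and (i) and (ii) together imply that $\sum_kx_k$ converges.

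Conversely, suppose that $\sum_kx_k$ converges in measure. Choose $n_1<n_2<\cdots$ such that the blocks $I_j=(n_j,n_{j+1}]$ satisfy
\begin{equation}\label{blocks}
\nu\Big(\sum_{k\in I_j}x_k,\,2^{-j}\Big)\le2^{-j}.
\end{equation}
By Theorem~\ref{main}(i), each block has a $(C2^{-j},C2^{-j})$-truncation, given by $e_j$, $f_j$ and $(m_k,y_k')_{k\in I_j}$. Put $m_k=0$ for $k\le n_1$. Note that $\sum_{k\in I_j}\|y_k'\|_2^2\le C4^{-j}\T(1)$.

Given $\eps$, take $e=\bigwedge_{j\ge J}e_j$ and $f=\bigwedge_{j\ge J}f_j$ with $J$ large. Put $y_k=ey_k'f$ for $k>n_J$, and $y_k=0$ otherwise. Then (ii) holds. By the first part of the proof, $\sum_k(x_k-m_k)$ converges in measure, which gives (i).
\end{proof}

When $\N=\mathbb C$, one has $e=f=1$ for small $\eps$, and the conditions reduce to Kolmogorov's. We end with the Khintchine theorem in $L_0$ announced in the introduction.

\begin{theorem}
Let $c_k\in L_0(\N)$ for $k\ge1$. The series $\sum_kr_k\otimes c_k$ converges in measure if and only if $c_k=a_k+b_k$ with $a_k,b_k\in L_0(\N)$ such that $\sum_k|a_k|^2$ and $\sum_k|b_k^*|^2$ converge in measure.
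\end{theorem}

\begin{proof}
Suppose that $\sum_k|a_k|^2$ converges in measure, and let $\eps>0$. For $l,l'$ large, the projection $f=\chi_{[0,\eps^2]}(\sum_{k=l}^{l'}|a_k|^2)$ satisfies $\T(f^\perp)<\eps$ and
\[
\Big\|\sum_{k=l}^{l'}r_k\otimes a_kf\Big\|_2^2\le\eps^2\T(1).
\]
So $\sum_kr_k\otimes a_k$ converges in measure. The row part is treated by taking adjoints.

Conversely, choose blocks as in \eqref{blocks}, and let $e_j,f_j$ be given by Corollary~\ref{Kh}(i). For $k\in I_j$, put $b_k=e_j^\perp c_kf_j$ and $a_k=c_k-b_k$. For $k\le n_1$, put $a_k=c_k$ and $b_k=0$. Then $\sum_{k\in I_j}|b_k^*|^2$ has rank at most $13\cdot2^{-j}$. Since $a_kf_j=e_jc_kf_j$,
\[
f_j\Big(\sum_{k\in I_j}|a_k|^2\Big)f_j\le32\cdot4^{-j},\qquad\T(f_j^\perp)\le13\cdot2^{-j}.
\]
These bounds are summable in $j$, so both series of positive operators converge in measure.
\end{proof}

\end{document}
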